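\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\sT}{\mathsf T}
\newcommand{\sB}{\mathsf B}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ed}{E_{\mathrm{dim}}}
\newcommand{\Em}{E_{\mathrm{meas}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title{Exceptional times for singular sets of heat flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how often the spatial singular set $S_t$ of a solution of a second-order parabolic equation in $\R^n$ can fail to have codimension two. For Lipschitz leading coefficients, $\dim_HS_t\le n-2$ outside a set of times of Hausdorff dimension at most $1/3$. This bound becomes $1/(k+2)$ for $C^{k-1,1}$ coefficients and zero for smooth ones. For time-independent Lipschitz coefficients, the $(n-2)$-dimensional Minkowski content of $S_t$ is locally finite outside a set of times of dimension at most $1/2$, and it is locally $L^p$ in time for all $p<2$. We construct Dirichlet heat flows showing that the exponents $1/3$, $1/(k+2)$ and $2$ are optimal for all $n\ge2$, and that $1/2$ is optimal for all $n\ge3$.
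\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$, let $\Omega\subset\R^n$ be a domain, and let $I$ be an open interval. We study real solutions of
\begin{equation}\label{eq}
\partial_tu=a^{ij}\partial_{ij}u+b\cdot\nabla u+cu\qquad\text{in }\Omega\times I.
\end{equation}
Here $(a^{ij})$ is symmetric, uniformly elliptic and Lipschitz for the parabolic distance $|(x,t)|=\max\{|x|,|t|^{1/2}\}$, and $b,c$ are bounded. Solutions lie in $W^{2,1}_{p,\mathrm{loc}}$ for all finite $p$, and we always assume that $u(\cdot,t)\not\equiv0$ for every $t$. The main example is a \emph{Dirichlet heat flow}, that is, a nonzero solution of
\begin{equation}\label{dirichlet}
\partial_tu=\dv(A(x)\nabla u)\ \text{ in }\Omega\times(0,\infty),\qquad u|_{\partial\Omega}=0,\qquad u(\cdot,0)\in L^2(\Omega),
\end{equation}
where $\Omega$ is bounded and smooth and $A$ is symmetric, uniformly elliptic and Lipschitz. The spatial singular set is
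\[
S_t=\{x\in\Omega:\ u(x,t)=0,\ \nabla u(x,t)=0\}.
\]
For a Dirichlet heat flow, $\Sigma_t$ denotes the corresponding subset of $\overline\Omega$.

On an interval, with suitable boundary conditions, Angenent \cite{An} proved that multiple zeros occur only at isolated times. In higher dimensions the counterpart of having no multiple zero is that $S_t$ has codimension two. The caloric function $x_1^2+2t$ shows that this can fail, so we introduce two sets of exceptional times:
\begin{align*}
\Ed&=\{t:\ \dim_HS_t>n-2\},\\
\Em&=\{t:\ \cH^{n-2}(S_t\cap K)=\infty\text{ for some compact }K\subset\Omega\}\supset\Ed.
\end{align*}
Jiang and Wang asked whether $\Ed$ is bounded for every Dirichlet heat flow; see \cite{CW}. Chen and Wang \cite{CW} proved that it is when $A$ is smooth, with a uniform bound on $\cH^{n-2}(\Sigma_t)$ for large $t$. They also found a Lipschitz example in $\R^3$ where $\Ed$ contains a sequence tending to infinity. Exceptional times therefore cannot be avoided by waiting, and the underlying question is the following: \textit{how large can the sets $\Ed$ and $\Em$ be?}

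We recall the elliptic theory first. Han \cite{H94} showed that singular sets are countably $(n-2)$-rectifiable. For smooth coefficients, local finiteness of their $\cH^{n-2}$ measure is due to Han, Hardt and Lin \cite{HHL}; critical sets are treated in \cite{HHHN}. For Lipschitz coefficients, Cheeger, Naber and Valtorta \cite{CNV} bounded the Minkowski dimension, and Naber and Valtorta \cite{NV} the Minkowski content.

For parabolic equations, nodal sets were estimated by Lin \cite{Lin} and by Han and Lin \cite{HL}, and the asymptotics at a zero were described by X.-Y. Chen \cite{Ch} and Han \cite{H98}. Huang and Jiang \cite{HJ} proved that the nodal set has locally finite $\cH^{n-1}$ measure at every time. The closest result to ours is that of Hallgren, Koirala and Ma \cite{HKM}. Their space-time Minkowski estimate for \eqref{eq} shows that $\Em$ has Lebesgue measure zero, and that $\cH^{n-1}(S_t)=0$ for $\cH^{1/2}$-almost every $t$. It gives no bound below $1$ for the dimension of $\Ed$ or $\Em$.

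For an integer $k\ge1$, call the coefficients \emph{$k$-regular} if, near every point $z$, the $a^{ij}$ agree with polynomials up to $O(|\cdot-z|^k)$, and $b,c$ agree with polynomials up to $O(|\cdot-z|^{k-1})$. The case $k=1$ is our standing assumption. A Dirichlet heat flow with $A\in C^{k-1,1}$ has $k$-regular coefficients. Our first theorem concerns dimension.

\begin{theorem}\label{thm:dim}
Let $u$ solve \eqref{eq} with $k$-regular coefficients.
\begin{enumerate}
\item For $n-2<s\le n-1$,
\[
\dim_H\{t:\ \dim_HS_t\ge s\}\le\frac{n-1-s}{k+2}.
\]
In particular, $\dim_H\Ed\le1/(k+2)$.
\item $\cH^{n-1}(S_t)=0$ for all but countably many $t$.
\item If $n=2$, then $\dim_H\Em\le1/(k+2)$. If the coefficients are smooth, then $\dim_H\Em=0$ for every $n$.
\end{enumerate}
\end{theorem}

The second theorem concerns measure. For compact $K\subset\Omega$ put
\[
\mathcal M_K(t)=\sup_{0<r<1}r^{-2}\,|\{x:\dist(x,S_t\cap K)<r\}|,
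\]
so that $\cH^{n-2}(S_t\cap K)\le C(n)\mathcal M_K(t)$.

\begin{theorem}\label{thm:meas}
Let $u$ solve \eqref{eq}. Assume that the coefficients are independent of time or, more generally, that $\partial_t^ju\in L^\infty_{\mathrm{loc}}$ for all $j$. Then for every compact $K\subset\Omega$,
\[
\dim_H\{t:\ \mathcal M_K(t)=\infty\}\le\frac12,\qquad \mathcal M_K\in L^p_{\mathrm{loc}}(I)\quad\text{for }1\le p<2.
\]
In particular, $\dim_H\Em\le1/2$.
\end{theorem}

For Dirichlet heat flows the estimates hold up to the boundary and uniformly at large time. This gives a substitute for \cite[Theorem 1.1]{CW} in the Lipschitz class, where that theorem fails.

\begin{corollary}\label{cor}
For every Dirichlet heat flow, $\dim_H\Sigma_t\le n-2$ outside a set of times of dimension at most $1/3$, and $\cH^{n-2}(\Sigma_t)<\infty$ outside a set of times of dimension at most $1/2$. Moreover,
\[
\sup_{T\ge1}\int_T^{T+1}\cH^{n-2}(\Sigma_t)^p\,dt<\infty\qquad\text{for }1\le p<2.
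\]
\end{corollary}

Theorem \ref{thm:dim} comes from viewing the exceptional times as critical values of a function of $n-1$ variables, to which we apply Yomdin's method \cite{Yo}. The slicing step is familiar from Morse--Sard theory \cite{FKR} and from the Stefan problem \cite{FRS}. The proof of Theorem \ref{thm:meas} has two parts. We first adapt the covering argument of \cite{NV,HJ} to bound $\mathcal M_K(t)$ by a weighted count of the cubes on which $u$ changes rapidly in time. We then use smoothness in time to show that, over all times, only about $r^{1-n}$ parabolic cubes of size $r$ enter this count. The singular set as a whole can meet $r^{-n}$ of them.

Our last theorem shows that the exponents are optimal, already for \eqref{dirichlet}.

\begin{theorem}\label{thm:sharp}
Let $n\ge2$ and $k\ge1$. On a suitable bounded smooth domain in $\R^n$, each of the following occurs for some Dirichlet heat flow with finitely many eigenmodes and with $A\in C^{k-1,1}(\overline\Omega)$.
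\begin{enumerate}
\item Given $0<\gamma<\min\{\frac12,\frac{n-1}{k+2}\}$ and $s<n-1-(k+2)\gamma$, there is a compact set $E\subset\Em$ with $\dim_HE\ge\gamma$ such that $\dim_HS_t\ge s$ for all $t\in E$.
\item Given $p>2$, there is a compact $K\subset\Omega$ such that $t\mapsto\cH^{n-2}(S_t\cap K)$ is not in $L^p_{\mathrm{loc}}(0,\infty)$.
\end{enumerate}
\end{theorem}

\begin{remark}
Over all Dirichlet heat flows with Lipschitz $A$, the supremum of $\dim_H\Ed$ is thus exactly $1/3$. The supremum of $\dim_H\Em$ is exactly $1/3$ for $n=2$ and exactly $1/2$ for $n\ge3$. Theorem \ref{thm:dim}(1) is optimal for all $n,k,s$. We do not settle the endpoint $p=2$, or the best bound for $\Em$ when $n\ge3$ and $2n-4<k<\infty$. We do not claim Theorem \ref{thm:meas} without regularity in time.
\end{remark}

\begin{remark}
The almost-everywhere bound for $\cH^{n-2}(S_t\cap K)$ is worded in \cite{HKM} with a constant independent of $t$. By Theorem \ref{thm:sharp}(2), no such constant exists for variable coefficients. Almost-everywhere finiteness does follow from their space-time estimate. Our proofs do not use \cite{HKM}.
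\end{remark}

\part*{Part I. Upper Bounds for the Exceptional Times}

Section \ref{sec:pre} replaces $u$ by a caloric polynomial at each scale. Theorem \ref{thm:dim} is proved in Section \ref{sec:dim}. Section \ref{sec:slice} contains the estimate on one time slice, and Section \ref{sec:count} proves Theorem \ref{thm:meas} and Corollary \ref{cor}.

\section{Preliminaries}\label{sec:pre}

For $z=(x,t)$ let $Q_r(z)=B_r(x)\times(t-r^2,t]$, $Q_r=Q_r(0)$ and $M(z,r)=\sup_{Q_r(z)}|u|$. Write $r\circ(x,t)=(rx,r^2t)$ and $r_j=2^{-j}$. Put $L_z=a^{ij}(z)\partial_{ij}$, and call solutions of $\partial_tw=L_zw$ \emph{$z$-caloric}.

Degrees of polynomials are parabolic, so $t$ has degree two. We write $P^i$ for the homogeneous part of $P$ of degree $i$, $|P^i|$ for the Euclidean norm of its coefficients, and $\|P\|=\max_i|P^i|$. A $z$-caloric polynomial of bounded degree satisfies $\|P\|\simeq\|P(\cdot,0)\|$.

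Fix a compact set $K\subset\Omega$, a compact interval $I_0\subset I$, and $\mathcal K=K\times I_0$. Constants are uniform over $z\in\mathcal K$ unless indicated otherwise. Fix $p_0>n+2$ and let $[f]_{z,r}=(\fint_{Q_r(z)}|f|^{p_0})^{1/p_0}$. Interior estimates bound $r^2[\nabla^2u]_{z,r}$, and the rescaled parabolic $C^{1,\alpha}$ norm of $u$ on $Q_r(z)$ for some $\alpha>0$, by $CM(z,2r)$.

\subsection{Doubling and polynomial approximation}

\begin{lemma}[{\cite[Theorems 2 and 3]{EFV}}]\label{lem:EFV}
Let $Q_{4R}(z)\Subset\Omega\times I$, and suppose that $\int_{Q_{4R}(z)}u^2\le\Theta\int_{B_R(x)}u(\cdot,t)^2$. There are $C$ and $\bar r>0$, depending only on $n,R,\Theta$ and the bounds on the coefficients, such that
\[
\int_{B_{2r}(x)}u(\cdot,t)^2\le C\int_{B_r(x)}u(\cdot,t)^2\quad(r\le R/2),\qquad
\int_{Q_{2r}(z)}u^2\le C\int_{Q_r(z)}u^2\quad(r\le\bar r).
\]
\end{lemma}

By the first inequality and connectedness, $u(\cdot,t)$ vanishes on no ball. Hence one $\Theta$ works for all $z\in\mathcal K$. The second inequality and local boundedness give an integer $\Lambda\ge1$ such that, after decreasing $\bar r$,
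\begin{equation}\label{doubling}
M(z,2r)\le2^\Lambda M(z,r),\qquad M(z,r)\ge cr^\Lambda\qquad(z\in\mathcal K,\ r\le\bar r).
\end{equation}
Put $D=\Lambda+1$.

\begin{lemma}\label{lem:approx}
There is $j_0$ such that for $z\in\mathcal K$ and $j\ge j_0$ one can choose a $z$-caloric polynomial $P_j=P_j(z)$ of degree at most $D$ with $\|P_j\|\simeq M(z,r_j)$ and
\begin{equation}\label{approx}
\sup_{w\in Q_4}|u(z+r_j\circ w)-P_j(w)|\le Cr_j\|P_j\|.
\end{equation}
\end{lemma}

\begin{proof}
Let $w_\rho$ be the $z$-caloric function on $Q_\rho(z)$ with the parabolic boundary values of $u$. Since $[(\partial_t-L_z)u]_{z,\rho}\le C\rho^{-1}M(z,\rho)$, we have $|u-w_\rho|\le C\rho M(z,\rho)$ on $Q_\rho(z)$. Put $r=r_j$ and $\rho_i=2^{i+3}r$, and choose $h$ with $\bar r/2<\rho_h\le\bar r$. Apply derivative estimates to each term of
\[
w_{\rho_0}=w_{\rho_h}+\sum_{i<h}(w_{\rho_i}-w_{\rho_{i+1}}).
\]
On $Q_{4r}(z)$, the function $w_{\rho_0}$ then differs from its Taylor polynomial of degree $D$ at $z$ by at most
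\[
Cr^{D+1}M(z,\bar r)+C\sum_{i<h}2^{-i(D+1)}\rho_iM(z,\rho_i)\le CrM(z,r),
\]
by \eqref{doubling}. Take $P_j$ to be this polynomial, rescaled.
\end{proof}

\subsection{The dominant degree}

As in \cite{Ch}, we treat rescaling as a dynamical system. Let $d_j(z)$ be the least $i$ with $|P_j^i|=\|P_j\|$, and set
\[
H_j(z)=P_j^{d_j}/\|P_j\|,\qquad u_{z,j}(w)=u(z+r_j\circ w)/\|P_j\|.
\]
We say that $z$ is \emph{$\eps$-homogeneous at scale $j$} if $\sup_{Q_4}|u_{z,j}-H_j(z)|\le\eps$.

\begin{lemma}\label{lem:dyn}
After increasing $j_0$, the following hold for all $z\in\mathcal K$.
\begin{enumerate}
\item $d_j(z)$ is nonincreasing for $j\ge j_0$.
\item For each $\eps>0$ there is $L\ge2$ such that $z$ is $\eps$-homogeneous at scale $j$ whenever $j-L\ge j_0$ and $d_{j-L}(z)=d_{j+L}(z)$.
\item If $j_0\le i\le j$ and $d_i(z)=d_j(z)$, then $|H_i(z)-H_j(z)|\le Cr_i$.
\item With $d(z)=\lim_jd_j(z)$, we have $M(z,r)\simeq r^{d(z)}$, with constants depending on $z$. If $x\in S_t$, then $d(z)\ge2$.
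\end{enumerate}
\end{lemma}

\begin{proof}
Comparing \eqref{approx} at consecutive scales gives
\begin{equation}\label{rec}
P_{j+1}^i=2^{-i}P_j^i+O(r_j\|P_j\|).
\end{equation}
Let $\omega_j^d=\max_{i>d}|P_j^i|/\max_{i\le d}|P_j^i|$, so that $d_j\le d$ if and only if $\omega_j^d\le1$. By \eqref{rec}, for a large $C$,
\[
\omega_{j+1}^d\le\tfrac23\omega_j^d+Cr_j\qquad\text{whenever }Cr_j(1+\omega_j^d)\le1.
\]
This proves (1).

In (2), let $d$ be the common degree and fix a small $\eps'>0$. Iterating from $j-L$ gives $\omega_j^d\le C(2/3)^L\le\eps'$ for large $L$. If $d\ge1$ and $\omega_j^{d-1}\le1/\eps'$, then iterating from $j$, where $r_j\le2^{-L}$, gives $\omega_{j+L}^{d-1}\le1$ for large $L$. This contradicts $d_{j+L}=d$. Thus $\|P_j-P_j^d\|\le\eps'\|P_j\|$, and (2) follows from \eqref{approx}.

As long as $d_j=d$, \eqref{rec} reads $P_{j+1}^d=2^{-d}P_j^d+O(r_j|P_j^d|)$. The relative errors are summable, which gives (3) and the first part of (4). At a singular point $M(z,r)=O(r^{1+\alpha})$, so $d(z)\ge2$.
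\end{proof}

\subsection{Cone splitting}

For a homogeneous polynomial $H$, let $s_1(H)\ge\dots\ge s_n(H)$ be the singular values of the linear map $\xi\mapsto\xi\cdot\nabla H(\cdot,0)$, and put $s_{n+1}=0$. Let $V_m(H)$ be the span of the last $n-m$ vectors of a corresponding orthonormal basis of $\R^n$. Then
\begin{equation}\label{sing}
s_m(H)\dist(\xi,V_m(H))\le|\xi\cdot\nabla H(\cdot,0)|.
\end{equation}

\begin{lemma}\label{lem:two}
Let $z,z'\in\mathcal K$ be $\eps$-homogeneous at scale $j$, with $|z-z'|\le r_j$ and $d_j(z)=d_j(z')$. Then $\xi=(x'-x)/r_j$ satisfies $|\xi\cdot\nabla H_j(z)|\le C\eps$.
\end{lemma}

\begin{proof}
Let $d$ be the common degree, $z'-z=r_j\circ\zeta$, $\mu=\|P_j(z)\|$ and $\mu'=\|P_j(z')\|$. On $B_1\times(-2,-1)$, and hence coefficientwise,
\[
\mu H_j(z)(\cdot+\zeta)-\mu'H_j(z')=O(\eps(\mu+\mu')).
\]
We may assume that $\eps$ is small. The part of degree $d$ gives $\mu'\le2\mu$, and the part of degree $d-1$ is $\mu\,\xi\cdot\nabla H_j(z)$.
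\end{proof}

\begin{lemma}\label{lem:steady}
There is $\delta>0$ with the following property. Let $z=(x,t)\in\mathcal K$ and $r_j\le\delta$. Let $H$ be homogeneous of degree $d\in[2,D]$, with
\[
|H|=1,\qquad|\partial_tH|\le2\delta,\qquad\sup_{Q_4}|u_{z,j}-H|\le\delta.
\]
Then $s_2(H)\ge\delta$. If also $s_3(H)\le\delta$, then every $y\in S_t\cap K$ with $|y-x|\le r_j$ satisfies
\[
d_{j+1}(y,t)=d,\qquad\dist(y-x,V_2(H))\le r_j/4.
\]
\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $\delta\to0$. Along a subsequence $d$ is constant, $z\to z_\infty$, and $H$ and $u_{z,j}$ converge to a polynomial $H_\infty\ne0$. By \eqref{approx} it is $z_\infty$-caloric, and it is independent of $t$. So it is harmonic after a linear change of variables. Since $d\ge2$, it is not a function of one variable, and $s_2(H_\infty)>0$.

Suppose that $s_3(H)\to0$. Then $H_\infty$ is invariant along $V=V_2(H_\infty)=\lim V_2(H)$. It is a homogeneous harmonic polynomial of two variables, so its critical set is $V$. The functions $u_{z,j}(\cdot,0)$ converge in $C^1(B_2)$, so every limit of $(y-x)/r_j$ lies in $V$. By the invariance and \eqref{approx}, $P_{j+1}(y,t)/\|P_j(z)\|\to2^{-d}H_\infty$. All the conclusions therefore hold eventually, a contradiction.
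\end{proof}

This $\delta$ is fixed for the rest of Part I.

\section{Exceptional times as critical values}\label{sec:dim}

Assume that the coefficients are $k$-regular, and fix $\beta\in(k-1,k)$. We need a pointwise expansion of the kind proved in \cite{H98}.

\begin{lemma}\label{lem:exp}
Let $x\in S_t$, $z=(x,t)$ and $d=d(z)$. There is a polynomial $T_z$ of degree less than $d+\beta$ with
\begin{equation}\label{exp}
\sup_{Q_r}|u(z+\cdot)-T_z|=O(r^{d+\beta}).
\end{equation}
Its lowest nonzero homogeneous part $\Pi_z$ has degree $d$ and is $z$-caloric.
\end{lemma}

\begin{proof}
Take $z=0$. Write $v=O_*(r^\mu)$ if $\sup_{Q_r}(|v|+r|\nabla v|)+r^2[\nabla^2v]_{0,r}=O(r^\mu)$.

If $\mu>2$ is not an integer and $[(\partial_t-L_0)v]_{0,r}=O(r^{\mu-2})$, then $v$ is a caloric polynomial plus $O_*(r^\mu)$. Indeed, the caloric replacements $w_\rho$ of $v$ satisfy $|v-w_\rho|\le C\rho^\mu$. Sum the Taylor polynomials of degree $\lfloor\mu\rfloor$ of $w_{\rho/2}-w_\rho$ over dyadic $\rho$, and add that of the first $w_\rho$. On $Q_r$, the remainders with $\rho>r$ are $O(\rho^\mu(r/\rho)^{\lfloor\mu\rfloor+1})$, and the polynomials with $\rho\le r$ are $O(\rho^\mu(r/\rho)^{\lfloor\mu\rfloor})$. Both sum to $O(r^\mu)$. Interior estimates control the derivatives.

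By Lemma \ref{lem:dyn}(4), $u=O_*(r^d)$. Suppose that $u=T+O_*(r^\mu)$ with $\mu\ge d$, where the polynomial $T$ has no terms of degree below $d$. By \eqref{eq} and $k$-regularity, $(\partial_t-L_0)u$ is a polynomial plus a function $f$ with $[f]_{0,r}=O(r^{d+k-2}+r^{\mu-1})$. The operator $\partial_t-L_0$ is onto on polynomials. The previous paragraph therefore gives an expansion of $u$ to any nonintegral order $\mu'\in(d,\min\{\mu+1,d+k\}]$. Finitely many steps give \eqref{exp}. By Lemma \ref{lem:dyn}(4), $\Pi_z$ has degree $d$. It is a limit of multiples of the $P_j(z)$, so it is caloric.
\end{proof}

Call a singular point $z$ \emph{static} if $\partial_t\Pi_z=0$. In that case $s_2(\Pi_z)>0$, as in Lemma \ref{lem:steady}. For $F\subset\Omega\times I$ let $F_t=\{x:(x,t)\in F\}$.

\begin{proposition}\label{prop:strata}
At every time the static singular points form a set of dimension at most $n-2$. The nonstatic singular points form a countable union of bounded sets $F$ with the following properties.
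\begin{enumerate}
\item For an orthogonal projection $\pi$ onto a hyperplane of $\R^n$, the map $(x,t)\mapsto\pi x$ is bi-Lipschitz on $F$ with the parabolic distance.
\item The times of any subset of $F$ of diameter at most $\rho$ lie in $C_F$ intervals of length $\rho^{2+\beta}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Split the singular points into countably many sets $F$, each entirely static or entirely nonstatic, as follows. On $F$ the order $d$ is constant, $T_z$ is bounded, and \eqref{exp} is uniform. In the static case $s_2(\Pi_z)$ is bounded below. In the nonstatic case $s_1(\Pi_z)$ and $|\partial_t\Pi_z(\cdot,0)|$ are bounded below. Subdivide further so that the diameter of $F$ and the oscillation of $\Pi_z$ on $F$ are small in terms of these bounds. Constants may now depend on $F$. Fix $z_0\in F$.

Let $z,z'\in F$, $z'-z=(\xi,\tau)$ and $|z'-z|\le\rho\le\operatorname{diam}F$. The expansions at $z$ and $z'$ both apply on $B_\rho(x')\times(t'-2\rho^2,t'-\rho^2)$, so the two polynomials differ there by $O(\rho^{d+\beta})$. Since $T_{z'}$ vanishes to order $d$, we get for multi-indices $\nu$
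\begin{equation}\label{whitney}
|\partial_x^\nu T_z(\xi,\tau)|\le C\rho^{d+\beta-|\nu|},\qquad|\nu|<d.
\end{equation}
Put $\beta'=\min\{\beta,1\}$. The cases $|\nu|=d-1$ give
\begin{equation}\label{cone}
|\xi\cdot\nabla\Pi_z(\cdot,0)|\le C\rho^{1+\beta'}.
\end{equation}
If $F$ is static, take $\tau=0$ and $\rho=|\xi|$. By \eqref{sing}, the projection onto $V_2(\Pi_{z_0})$ is bi-Lipschitz on each $F_t$. This proves the first assertion.

Let $F$ be nonstatic. For $|\nu|=d-2$,
\[
\partial_x^\nu T_z(\xi,\tau)=\tau\,\partial_t\partial_x^\nu\Pi_z+\tfrac12(\xi\cdot\nabla)^2\partial_x^\nu\Pi_z+O(\rho^3).
\]
Choose $\nu$ with $|\partial_t\partial_x^\nu\Pi_z|\ge c$. Then \eqref{whitney} and \eqref{cone} give $|\tau|\le C\rho^{2+\beta'}$. Taking $\rho=|z'-z|$, we find $|z'-z|=|\xi|$. Now \eqref{cone} proves (1), with the hyperplane $V_1(\Pi_{z_0})$.

For (2), fix $z$ in the subset and put $f=\partial_x^\nu T_z$. On the cylinder $|(\xi,\tau)|\le\rho$ we have $|\partial_tf|\ge c/2$. By \eqref{whitney}, all differences $z'-z$ lie in
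\[
G=\{|(\xi,\tau)|\le\rho:\ |f|\le C\rho^{2+\beta},\ |\nabla f|\le C\rho^{1+\beta}\}.
\]
The sets of this form make up one semialgebraic family. Apply definable choice and $C^1$ cell decomposition \cite[Chapters 6 and 7]{vdD} to this family. The projection of $G$ to the $\tau$-axis splits into a bounded number of points and open intervals, and over each interval $G$ has a $C^1$ section $\xi(\tau)$ with monotone coordinates. Such a section has length at most $2n\rho$. Integrating $\frac{d}{d\tau}f(\xi(\tau),\tau)$ along it gives
\[
\tfrac c2|\tau_2-\tau_1|\le2C\rho^{2+\beta}+C\rho^{1+\beta}\cdot2n\rho.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
Let $F$ be one of the sets above. Cover it by $Cr_j^{1-n}$ subsets of diameter at most $r_j$, and cut the time axis into intervals of length $r_j^{2+\beta}$. The times of each subset meet a bounded number of intervals. Letting $\beta\to k$, we obtain
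\begin{equation}\label{nonstatic}
\dim_H\{t:\ S_t\text{ contains a nonstatic point}\}\le\frac{n-1}{k+2}.
\end{equation}

Let $n-2<s'<s$. Call an interval heavy if it is met by more than $r_j^{-s'}$ subsets. There are at most $Cr_j^{s'+1-n}$ heavy intervals. If $\dim_HF_t>s'$, then $t$ lies in a heavy interval for all large $j$. These times have dimension at most $(n-1-s')/(2+\beta)$. If $\dim_HS_t\ge s$, then $\dim_HF_t>s'$ for some $F$. Letting $s'\to s$ and $\beta\to k$ proves (1).

On $F$, the time is a Lipschitz function of $\pi x$. Extend it to the hyperplane. Only countably many of its level sets have positive measure, and $F_t$ is a Lipschitz image of part of a level set. This proves (2).

For (3), let $z$ be static. Then $r^{-d}u(x+r\,\cdot,t)$ converges in $C^1_{\mathrm{loc}}$ to $\Pi_z$, which is harmonic after a linear change of variables. If $n=2$, its only critical point is $0$, so $x$ is isolated in $S_t$. For smooth coefficients the convergence is smooth. We then use \cite[Lemma 3.9]{CW}, which builds on \cite{HHL,HHHN}: if a function is sufficiently close in $C^{2(d-1)^2+1}(B_1)$ to a given nonzero homogeneous harmonic polynomial of degree $d\ge2$, then its critical set has finite $\cH^{n-2}$ measure near $0$. In both cases $\Em$ is contained in the set in \eqref{nonstatic}. In the smooth case we let $k\to\infty$.
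\end{proof}

\section{A codimension-two estimate on one time slice}\label{sec:slice}

Fix a dyadic grid of half-open cubes in $\R^n$ whose cubes of generation $j$ have diameter $r_j$. Write $r(q)$ for the diameter of $q$. A point $z\in\mathcal K$ is \emph{unsteady at scale $j$} if $|\partial_tH_j(z)|\ge\delta$. A cube of generation $j$ is \emph{unsteady at time $t$} if it contains some $x\in S_t\cap K$ such that $(x,t)$ is unsteady at scale $j$. Let $N_j(t)$ be the number of these cubes.

\begin{proposition}\label{prop:slice}
For every $t\in I_0$,
\[
\mathcal M_K(t)\le C+C\sum_{j\ge j_0}r_j^{n-2}N_j(t).
\]
\end{proposition}

\begin{proof}
We fix $t$ and write $x$ for $(x,t)$. Choose $\eps$ small in terms of $\delta$, then $L$ from Lemma \ref{lem:dyn}(2), then $j_1\ge j_0$ with $r_{j_1}$ small in terms of $\eps$.

\textbf{Step 1: reduction to trees.}
Use Lemma \ref{lem:dyn}(3) and finite $\eps$-nets to split $S_t\cap K$ into a bounded number of sets $Y$ with the following property. There are homogeneous polynomials $H^{(d)}$ of degree $d$ and norm one, $2\le d\le D$, such that
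\[
|H_j(x)-H^{(d_j(x))}|\le2\eps\qquad(x\in Y,\ j\ge j_1).
\]
Fix $Y$ and $l\ge j_1$. It suffices to bound $r_l^{n-2}$ times the number of cubes of generation $l$ that meet $Y$.

Consider the cubes $q$ of generations $j\in[j_1,l]$ that meet $Y$, and put $d(q)=\max_{y\in Y\cap q}d_j(y)$. This number does not increase from parent to child. Call $q$ a \emph{root} if $j=j_1$ or if $d(q)$ is smaller than the value at its parent. The \emph{tree} of a root $q_0$ consists of the cubes $q\subset q_0$ with $d(q)=d(q_0)$. A cube of the tree is a \emph{leaf} if it has generation $l$ or if one of its children is a root. We claim that in each tree
\begin{equation}\label{tree}
\sum_{q\text{ leaf}}r(q)^{n-2}\le Cr(q_0)^{n-2}+\sum_{q\text{ unsteady}}r(q)^{n-2}.
\end{equation}
Every root of generation above $j_1$ is one of the $2^n$ children of a leaf. A chain of nested roots has at most $D$ members, and every cube of generation $l$ is a leaf. So $D$ iterations of \eqref{tree} prove the proposition.

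Let $q_0$ have generation $i$, and put $d=d(q_0)$ and $H=H^{(d)}$. For each cube $q$ of the tree, of generation $j$, choose $x_q\in Y\cap q$ with $d_j(x_q)=d$. Then also $d_i(x_q)=d$. Hence
\begin{equation}\label{pinched}
x_q\text{ is $\eps$-homogeneous, with degree $d$, at all scales in }[i+L,j-L].
\end{equation}
If $|\partial_tH|>2\delta$, every cube of the tree is unsteady and \eqref{tree} holds. Assume that $|\partial_tH|\le2\delta$. The cubes of generation below $i+L$ contribute at most $Cr_i^{n-2}$. We may therefore consider only cubes inside one fixed cube of generation $i+L$.

\textbf{Step 2: cubes of one generation.}
Let $m=3$ if $s_3(H)>\delta$, and $m=2$ otherwise. Let $\pi$ be the projection onto $V=V_m(H)$. Take $q,q'$ of generation $j$ with $|x_q-x_{q'}|>r_{j-L}$, and define $e$ by $r_{e+1}<|x_q-x_{q'}|\le r_e$. Then $i+L\le e\le j-L$, and
\[
\dist(x_q-x_{q'},V)\le r_e/4.
\]
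For $m=3$ this follows from \eqref{pinched}, Lemma \ref{lem:two} and \eqref{sing}, since $C\eps/\delta\le1/4$. For $m=2$ it follows from \eqref{pinched} and Lemma \ref{lem:steady}. Thus $|\pi(x_q-x_{q'})|\ge\frac12|x_q-x_{q'}|$. Consequently,
\begin{equation}\label{overlap}
\begin{gathered}
\text{a ball of radius $2r_j$ in $V$ contains $\pi x_q$}\\
\text{for at most $C$ cubes $q$ of generation $j$.}
\end{gathered}
\end{equation}
The tree therefore has at most $C2^{(j-i)(n-m)}$ cubes of generation $j$. If $m=3$, summing over $j$ gives \eqref{tree}. If $m=2$, we get the required bound for the leaves of generation $l$.

\textbf{Step 3: the remaining leaves when $m=2$.}
A leaf $q$ of generation $j<l$ contains a point $y_q\in Y$ with $d_{j+1}(y_q)<d$. Let $q'$ be another such leaf, of generation $j'\ge j+L$. By \eqref{pinched}, Lemma \ref{lem:steady} applies at $x_{q'}$ at all scales in $[i+L,j]$. At scale $j$ it shows that $|y_q-x_{q'}|>r_j$. At the scale $e$ with $r_{e+1}<|y_q-x_{q'}|\le r_e$ it then gives $|\pi(y_q-x_{q'})|>r_j/2$. Hence $|\pi(y_q-y_{q'})|>r_j/4$.

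So the balls in $V$ with centers $\pi y_q$ and radii $r(q)/8$ are disjoint when the generations differ by at least $L$. By \eqref{overlap} they have bounded overlap. They lie in a ball of radius $2r_i$ in $V$, and comparing volumes gives \eqref{tree}. When $n=2$, volume on $V=\{0\}$ means counting measure.
\end{proof}

\section{Counting unsteady cubes and the estimate at large time}\label{sec:count}

Assume from now on that $\partial_t^ju\in L^\infty_{\mathrm{loc}}$ for all $j$. For time-independent coefficients this follows by applying interior estimates to difference quotients in $t$.

\begin{proposition}\label{prop:count}
For each $\eta\in(0,1)$ there is $C$ such that the following hold for all large $l$.
\begin{enumerate}
\item The times in $I_0$ at which a given cube of generation $l$ is unsteady lie in $Cr_l^{-\eta}$ intervals of length $r_l^2$.
\item At most $Cr_l^{1-n-3\eta}$ cubes of generation $l$ meet $K\cap\bigcup_{t\in I_0}S_t$.
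\end{enumerate}
\end{proposition}

\begin{proof}
Cut $I_0$ into $Cr_l^{-\eta}$ intervals of length at most $r_l^\eta$, and fix one of them, $J$. Let $\tilde u$ be the Taylor polynomial of $u$ in the variable $t$ at a point of $J$, of degree $N=\lceil(\Lambda+1)/\eta\rceil$. Near $K$ we have $|u-\tilde u|\le Cr_l^{\Lambda+1}$ when $\dist(t,J)\le r_l^\eta$.

Let $q$ be a cube that meets $K$, with center $o$ and generation $j\in[j_*,l]$. The large number $j_*$ will not depend on $l$. Let $\mathcal P\subset L^2(B_1)$ be the space of polynomials in $x$ of degree at most $D$, and let $f(t)$ be the orthogonal projection of $\tilde u(o+r_j\,\cdot,t)$ onto $\mathcal P$. This is a $\mathcal P$-valued polynomial of degree at most $N$. Let $z=(x,t)\in(q\cap K)\times J$ and $\xi=(x-o)/r_j$. By \eqref{doubling} and \eqref{approx},
\begin{equation}\label{curve}
f(t+r_j^2s)=P_j(z)(\cdot-\xi,s)+O(r_j\|P_j(z)\|)
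\end{equation}
for $-1\le s\le0$ with $r_j^2|s|\le r_l^\eta$. In particular $|f(t)|\simeq\|P_j(z)\|$.

\textbf{Step 1: the times in $J$ at which $q$ is unsteady lie in $C$ intervals of length $r_j^2$.}
This is trivial if $r_j^2\ge r_l^\eta$. Otherwise \eqref{curve} shows that at such a time
\begin{equation}\label{moves}
\sup_{-1\le s\le0}|f(t+r_j^2s)-f(t)|\ge c\delta|f(t)|.
\end{equation}
The real polynomial $|f|^2$ has at most $2N$ complex zeros. If they are all at distance at least $R$ from $t$, then $|f|\le2^N|f(t)|$ on $[t-R,t+R]$. Markov's inequality gives $|f'|\le N^22^N|f(t)|/R$ there. This contradicts \eqref{moves} when $R$ is a large multiple of $r_j^2$. So $t$ is within $Cr_j^2$ of a zero. Taking $j=l$ proves (1).

\textbf{Step 2: covering the homogeneous points.}
Let $\sigma=2^{-g}\le\delta$ with $g$ an integer, and require $r_{j_*}\le\sigma$. Consider the points $z=(x,t)$ with $t\in J$ and $x\in q\cap K\cap S_t$ that are $\sigma$-homogeneous at scale $j$. We claim that their spatial positions meet at most $C_1\sigma^{1-n}$ cubes of generation $j+g$, where $C_1$ is independent of $\sigma$, $j$ and $l$. We may fix the value $d=d_j(z)$.

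Group the unsteady points by the intervals of Step 1. We have $s_1(H_j(z))\ge c$, because $H_j(z)$ is caloric and nonconstant with norm one. By Lemma \ref{lem:two}, the positions in one group lie within $C\sigma r_j$ of a hyperplane. They meet at most $C\sigma^{1-n}$ cubes.

The other points satisfy $s_2(H_j(z))\ge\delta$ by Lemma \ref{lem:steady}. The curve $f/|f|$ consists of at most $C(N)$ arcs on which every coordinate is monotone. Its image is therefore covered by $C/\sigma$ sets of diameter $\sigma$, and we group the points accordingly. By \eqref{curve},
\[
f(t)/|f(t)|=\mu H_j(z)(\cdot-\xi,0)+O(\sigma),\qquad\mu\simeq1.
\]
For $z,z'$ in one group, translate by $\xi'$ and compare the parts of degree $d-1$. This gives $|(\xi'-\xi)\cdot\nabla H_j(z)(\cdot,0)|\le C\sigma$. By \eqref{sing}, the positions in one group lie within $C\sigma r_j$ of an $(n-2)$-plane, so they meet at most $C\sigma^{2-n}$ cubes. The claim follows.

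\textbf{Step 3: iteration.}
We count as in \cite{CNV}. Fix $\sigma$ with $C_1\le\sigma^{-\eta}$, and let $h=\lfloor(l-j_*)/g\rfloor$. By Lemma \ref{lem:dyn}(1) and (2), each point fails to be $\sigma$-homogeneous at no more than $C_2$ of the scales $j_*+ig$, $0\le i<h$, with $C_2$ independent of $l$. There are at most $(h+1)^{C_2}$ possible sets of such scales. Fix one, and cover the corresponding singular points generation by generation. Use all $\sigma^{-n}$ subcubes at those scales, and Step 2 at the others. In total we need at most
\[
C(h+1)^{C_2}\sigma^{-nC_2}\sigma^{(1-n-\eta)h}\le Cr_l^{1-n-2\eta}
\]
cubes of generation $l$. Summing over $J$ proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:meas}]
For each cube in Proposition \ref{prop:count}(2), take the indicator function of the union of its intervals in (1). Let $F_l$ be $r_l^{n-2}$ times the sum of these functions. Proposition \ref{prop:slice} gives $\mathcal M_K\le C+C\sum_lF_l$ on $I_0$, the sum being over large $l$. If a measure $\mu$ satisfies $\mu(J)\le C|J|^\gamma$ for all intervals $J$, then
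\[
F_l\le Cr_l^{-1-3\eta},\qquad\int F_l\,d\mu\le Cr_l^{2\gamma-1-4\eta}.
\]
For $\gamma>\frac12+2\eta$, the Borel set $\{\sum F_l=\infty\}$ is null for every such $\mu$. By Frostman's lemma its dimension is at most $\frac12+2\eta$. Let $\eta\to0$.

Taking $\mu$ to be Lebesgue measure gives $\int F_l^p\,dt\le Cr_l^{2-p-(3p+1)\eta}$. For $p<2$ and small $\eta$, the series therefore converges in $L^p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We reflect across the boundary as in \cite{CW}, using a chart adapted to Lipschitz coefficients. Flatten the boundary smoothly, with coordinates $(y,s)$, $s\ge0$, and write the equation in the form \eqref{eq}. The function $g(y)=(a^{in}/a^{nn})_{i<n}(y,0)$ is Lipschitz. Let $g_s$ be its mollification at scale $s$. Then $(y,s)\mapsto(y-sg_s(y),s)$ is a $C^{1,1}$ change of variables near the boundary, after which $a^{in}=0$ on $\{s=0\}$ for $i<n$. The odd extension of $u$ now solves an equation \eqref{eq} with time-independent coefficients. None of its time slices vanishes, since $u(\cdot,t)$ vanishes on no ball. Theorems \ref{thm:dim} and \ref{thm:meas}, applied in finitely many charts, give the dimension bounds.

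The constants in Theorem \ref{thm:meas} depend on $u$ only through \eqref{doubling} and the bounds on finitely many $\partial_t^ju$. Let $\lambda_*$ be the lowest eigenvalue present in $u$, and $\Phi$ the corresponding component of the initial datum. As $T\to\infty$, the solutions $e^{\lambda_*T}u(\cdot,T+\cdot)$ converge to $e^{-\lambda_*t}\Phi$, uniformly on $\overline\Omega\times[-\frac12,2]$ with all time derivatives. Together with the limit, those with $T\ge1$ form a compact family, and no time slice of any member vanishes on a ball. So one $\Theta$ in Lemma \ref{lem:EFV} serves the whole family, and the $L^p$ bound is uniform in $T$.
\end{proof}

\part*{Part II. Heat Flows with Many Exceptional Times}

We work on $\T^n$, where $\T=\R/2\pi\mathbb Z$, with coordinates $X=(x,y)\in\T\times\T^{n-1}$. All solutions are odd in $x$. A point $(0,y)$ is then singular at time $t$ exactly when $\partial_xu(0,y,t)=0$.

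We arrange that $\partial_xu(0,y,t)$ behaves like $(t-\tau(y))^m$ with $m$ large. As in Whitney's example \cite{Wh}, $\tau$ takes many values on a Cantor set while varying by only $r^{k+2}$ at scale $r$. At each scale we also insert a ripple of relative size $r^k$, which is what $C^{k-1,1}$ coefficients allow. The ripple creates singular points during a time of about $r^{2+k/m}$. This is almost $r^2$, and it accounts for the exponent $1/2$.

The idea of modifying the coefficients on shrinking regions, so that eigenmodes cancel at chosen times, comes from \cite{CW}. There one mode is constant on these regions, and a single equation is corrected explicitly. We must solve $m+1$ equations with the same matrix. Section \ref{sec:lin} treats the linearized problem, Section \ref{sec:glue} solves the nonlinear problem at all scales at once, and Section \ref{sec:end} chooses the parameters.

\section{The model solution and the linearized problem}\label{sec:lin}

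\subsection{The model}

Fix $m\ge1$ and let $\mathcal T=\operatorname{span}\{e^{-\nu^2t}:1\le\nu\le m+1\}$. For $0<r\le1$ and $\tau\in\R$, the map
\[
J_{r,\tau}f=\big(r^{2i-2m-1}f^{(i)}(\tau)\big)_{i=0}^m
\]
is an isomorphism $\mathcal T\to\R^{m+1}$. The differential equation satisfied by $\mathcal T$ gives a matrix $\sT_r$ with
\begin{equation}\label{jets}
J_{r,\tau}(r^2f')=\sT_rJ_{r,\tau}f,\qquad J_{r,\tau+r^2s}=e^{s\sT_r}J_{r,\tau},\qquad\sT_r=\sT_0+O(r^2),
\end{equation}
where $\sT_0(v_0,\dots,v_m)=(v_1,\dots,v_m,0)$. Define a caloric function by
\[
U(x,t)=\sum_{\nu=1}^{m+1}c_\nu e^{-\nu^2t}\sin\nu x,\qquad\partial_xU(0,t)=\frac{t^m}{m!}+O(t^{m+1}).
\]
Every $c_\nu$ is nonzero, since a nontrivial sum of $m$ exponentials has no zero of order $m$. The vector function $h_r(x)=J_{r,0}U(rx,\cdot)$ solves
\[
h_r''=\sT_rh_r,\qquad h_r(0)=0,\qquad h_r'(0)=(0,\dots,0,1).
\]
We define $h_0$ by the same problem. Then $h_r=h_0+O(r^2)$ in $C^2_{\mathrm{loc}}$, and the $i$-th component of $h_0'$ is $x^{2m-2i}/(2m-2i)!$.

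\begin{lemma}\label{lem:unique}
Let $0\le r\le1$. If a smooth $\R^{m+1}$-valued function $W$ on a box satisfies $\Delta W=\sT_r^{T}W$ and $h_r'\cdot W=0$, then $W=0$.
\end{lemma}

\begin{proof}
Put $g=h_r'$ and $\phi_i=g^{(i)}\cdot W$. Since $g''=\sT_rg$,
\[
\Delta\phi_i=2g^{(i+2)}\cdot W+2g^{(i+1)}\cdot\partial_xW=2\partial_x\phi_{i+1}.
\]
Hence $\partial_x^i\phi_i=2^{-i}\Delta^i\phi_0=0$, so every $\phi_i$ is a polynomial in $x$.

If $r>0$, then $g=\sum_\nu\cos(\nu rx)\,e_\nu$ for a basis $(e_\nu)$ of $\R^{m+1}$. Invert a Vandermonde matrix, for even and for odd $i$ separately. We find that $\cos(\nu rx)\,e_\nu\cdot W$ and $\sin(\nu rx)\,e_\nu\cdot W$ are both polynomials in $x$. Since $\tan(\nu rx)$ is not rational, $e_\nu\cdot W=0$ for all $\nu$.

If $r=0$, the matrix with rows $g^{(2m)},\dots,g'',g$ is unitriangular with polynomial entries. So $W$ is a polynomial in $x$ of bounded degree. Therefore $\Delta_y^jW=(\sT_0^T-\partial_x^2)^jW$ vanishes for large $j$. Suppose that $W\ne0$, and replace it by the last nonzero $\Delta_y^jW$. The hypotheses still hold, and now $\partial_x^2W=\sT_0^TW$. This means that $W_{m-i}=\partial_x^{2i}W_m$ and $\partial_x^{2m+2}W_m=0$. By Taylor's formula,
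\[
0=g\cdot W=\sum_{i=0}^m\frac{x^{2i}}{(2i)!}\partial_x^{2i}W_m(x,y)=\frac{W_m(2x,y)+W_m(0,y)}2.
\]
Thus $W_m=0$ and $W=0$, a contradiction.
\end{proof}

\subsection{An approximate right inverse}

Fix $0<\theta\le1/16$ and points $Y_1,\dots,Y_N\in\{x=0\}\cap B_{1/8}$ with mutual distances at least $8\theta$. Any $N\le c_n\theta^{1-n}$ is possible. Put
\[
Z=\overline{B_1}\setminus\bigcup_iB_\theta(Y_i),\qquad Z^+=B_2\setminus\bigcup_i\overline{B_{\theta/2}(Y_i)}.
\]
When $r=1$, we replace both $\overline{B_1}$ and $B_2$ by $\T^n$ in these definitions. In either case $Z^+$ is connected. Fix an exponent $q>n$. Constants may depend on $n,k,m,q,\theta$ and the $Y_i$.

A pair $(v,\sB)$ is \emph{admissible} if $v$ is odd in $x$ and $\sB$ is a symmetric $n\times n$ matrix field whose entries $\sB_{xy_i}$ are odd in $x$ and whose other entries are even. The rescaled linearization of the equation, in the solution and the coefficients together, is
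\[
\mathcal L_r(v,\sB)=(\Delta-\sT_r)v+\dv(\sB\nabla h_r),
\]
where the last term is taken componentwise.

\begin{proposition}\label{prop:runge}
For each $\kappa>0$ there is $C_\kappa$ with the following property. For every $r\in\{1,\theta,\theta^2,\dots\}$ there is a linear map $R_r$ that sends each odd $F\in L^q(Z;\R^{m+1})$, extended by zero, to an admissible pair $(v,\sB)$ with compact support in $Z^+$, such that
\[
\|v\|_{W^{2,q}}+\|\sB\|_{C^k}\le C_\kappa\|F\|_{L^q},\qquad\|\mathcal L_r(v,\sB)-F\|_{L^q}\le\kappa\|F\|_{L^q}.
\]
\end{proposition}

\begin{proof}
It is enough to treat each fixed $r\in[0,1]$. Indeed, the map for $r=0$ and $\kappa/2$ works for all small $r$, and finitely many values remain.

\textbf{\textit{Density.}} We use the duality argument of Runge approximation theorems. Let an odd $w\in L^{q'}(Z^+)$ annihilate $\mathcal L_r(v,\sB)$ for all admissible pairs in $C_c^\infty(Z^+)$. Pairs of the opposite parity give even functions, so the parity restriction can be dropped. Varying $v$ gives $\Delta w=\sT_r^Tw$, so $w$ is smooth. Varying $\sB$ gives $h_r'\cdot\partial w=0$ for every first-order partial derivative $\partial$. By Lemma \ref{lem:unique}, $\nabla w=0$. Being odd on a connected set, $w$ vanishes. So the images of these pairs are dense among the odd functions in $L^q(Z^+)$.

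\textbf{\textit{Compactness.}} Take an even $\chi\in C_c^\infty(Z^+)$ equal to $1$ near $Z$, and put $v_0=\chi\Delta^{-1}F$. Here $\Delta^{-1}$ is the Newtonian potential, or the inverse on odd functions on $\T^n$. The error $\mathcal L_r(v_0,0)-F$ is bounded in $W^{1,q}$ by $C\|F\|_{L^q}$, so it is a compact linear function of $F$ with values in $L^q$. Approximate this operator within $\kappa$ by one of finite rank. By density, we can take the range of the latter to be spanned by finitely many $\mathcal L_r(v_i,\sB_i)$, with $(v_i,\sB_i)$ admissible and in $C_c^\infty(Z^+)$. Subtract the corresponding combination of these pairs from $(v_0,0)$.
\end{proof}

\subsection{The ripple}

Let $Y_*\in\{x=0\}$ be the point with $y=(\frac12,0,\dots,0)$. Note that $B_{1/8}(Y_*)\subset Z$.

\begin{proposition}\label{prop:ripple}
There is an admissible pair $(v_*,\sB_*)$ in $C_c^\infty(B_{1/8}(Y_*))$ with $\mathcal L_0(v_*,\sB_*)=0$, such that the zeroth component of $\partial_xv_*(0,y)$ equals $y_1-\frac12$ near $Y_*$.
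\end{proposition}

\begin{proof}
Take an odd $\Psi\in C_c^\infty(B_{1/8}(Y_*))$ such that $\psi=\partial_{y_1}\Psi$ equals $x^{2m+1}(y_1-\frac12)$ near $Y_*$. With $g=h_0'$, set
\[
\alpha_i=(-2\partial_x)^i\Delta^{2m-i}\psi,\qquad v_*=\sum_{i=0}^{2m}\alpha_ig^{(i)}.
\]
We have $(\Delta-\sT_0)(\alpha_ig^{(i)})=(\Delta\alpha_i)g^{(i)}+2(\partial_x\alpha_i)g^{(i+1)}$. Since $\Delta\alpha_i=-2\partial_x\alpha_{i-1}$ and $g^{(2m+1)}=0$, the sum telescopes:
\[
(\Delta-\sT_0)v_*=(\Delta^{2m+1}\psi)\,g.
\]
Let the only nonzero entries of $\sB_*$ be $(\sB_*)_{xy_1}=(\sB_*)_{y_1x}=-\Delta^{2m+1}\Psi$. The pair is admissible and $\mathcal L_0(v_*,\sB_*)=0$.

The zeroth component of $g$ is $x^{2m}/(2m)!$. So on $\{x=0\}$ near $Y_*$, that of $\partial_xv_*$ is
\[
\partial_x\alpha_{2m}+\alpha_{2m-1}=2^{2m-1}(2m+1)!\,(y_1-\tfrac12).
\]
Divide the pair by this constant factor.
\end{proof}

\section{Gluing along a Cantor set}\label{sec:glue}

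For a finite word $\omega$ in the letters $1,\dots,N$, let $r_\omega=\theta^{|\omega|}$, and define $X_\emptyset=0$ and $X_{\omega i}=X_\omega+r_\omega Y_i$. Write $\omega'$ for the parent of $\omega$. The limits $X_\varpi$ along infinite words $\varpi$ form a compact set $\mathcal C\subset\{x=0\}$. The sets $Z_\omega=X_\omega+r_\omega Z$ tile $\T^n\setminus\mathcal C$. The set $Z_\omega^+=X_\omega+r_\omega Z^+$ meets only the tiles of $\omega$, its parent and its children.

Let $\lambda>0$ be small, and let times $t_\omega$ be given with
\begin{equation}\label{times}
t_\emptyset=1,\qquad|t_\omega-t_{\omega'}|\le\lambda^2r_\omega^{k+2}.
\end{equation}
We regard functions of $(X,t)$ as $\mathcal T$-valued functions of $X$, and write
\[
f^\omega(X)=J_{r_\omega,t_\omega}f(X_\omega+r_\omega X),\qquad\sB^\omega(X)=\sB(X_\omega+r_\omega X).
\]
By \eqref{jets} and \eqref{times}, the maps $J_{r_\omega,t_\omega}$ and $J_{r_{\omega'},t_{\omega'}}$ define uniformly equivalent norms on $\mathcal T$.

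\begin{proposition}\label{prop:glue}
For all small $\lambda$ and all times satisfying \eqref{times}, there are a symmetric matrix $A\in C^{k-1,1}(\T^n)$ with $|A-\mathrm{Id}|\le\frac12$ and an odd $\mathcal T$-valued solution $u$ of $\partial_tu=\dv(A\nabla u)$ on $\T^n$, such that
\begin{equation}\label{shape}
\|u^\omega-h_{r_\omega}-\lambda r_\omega^kv_*\|_{C^1(Z)}\le C\lambda^2r_\omega^k\qquad\text{whenever }r_\omega\le\lambda.
\end{equation}
The constant $C$ does not depend on $\lambda$ or on the times.
\end{proposition}

\begin{proof}
\textbf{\textit{The approximate solution.}} Put $U_\omega=U(x,t-t_\omega)$. Choose a radial $\chi\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$, and define on $\T^n\setminus\mathcal C$ the locally finite sum
\[
\mathcal U=U_\emptyset+\sum_{\omega\ne\emptyset}\chi\Big(\frac{X-X_\omega}{r_\omega}\Big)(U_\omega-U_{\omega'}).
\]
On $Z_\omega^+$, the cutoffs of the strict ancestors of $\omega$ equal $1$. All others vanish, except those of $\omega$ and its children. Since $(U_\omega)^\omega=h_{r_\omega}$, \eqref{jets} and \eqref{times} give
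\begin{equation}\label{ansatz}
\|\mathcal U^\omega-h_{r_\omega}\|_{C^2(Z^+)}\le C\lambda^2r_\omega^k.
\end{equation}

\textbf{\textit{Weighted spaces.}} Let $\mathcal Y$ be the space of odd $\mathcal T$-valued functions, and $\mathcal X$ the space of admissible pairs of class $W^{2,q}_{\mathrm{loc}}\times C^k$ on $\T^n\setminus\mathcal C$, for which the following norms are finite:
\[
\|F\|_{\mathcal Y}=\sup_\omega r_\omega^{2-k}\|F^\omega\|_{L^q(Z)},\qquad
\|(v,\sB)\|_{\mathcal X}=\sup_\omega r_\omega^{-k}\big(\|v^\omega\|_{W^{2,q}(Z)}+\|\sB^\omega\|_{C^k(Z)}\big).
\]
We seek a zero of
\begin{align*}
\mathcal E(v,\sB)&=\dv\big((\mathrm{Id}+\sB)\nabla(\mathcal U+v)\big)-\partial_t(\mathcal U+v)\\
&=\mathcal E(0,0)+\mathcal L(v,\sB)+\dv(\sB\nabla v),
\end{align*}
where $\mathcal L(v,\sB)=(\Delta-\partial_t)v+\dv(\sB\nabla\mathcal U)$. By \eqref{ansatz}, $\|\mathcal E(0,0)\|_{\mathcal Y}\le C\lambda^2$. The term $\dv(\sB\nabla v)$ comes from a bounded bilinear map $\mathcal X\times\mathcal X\to\mathcal Y$. Moreover,
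\begin{equation}\label{scaledL}
r_\omega^2\,\mathcal L(v,\sB)^\omega=\mathcal L_{r_\omega}(v^\omega,\sB^\omega)+\dv\big(\sB^\omega\nabla(\mathcal U^\omega-h_{r_\omega})\big).
\end{equation}

\textbf{\textit{A right inverse.}} Given $F\in\mathcal Y$, take for each $\omega$ the pair supported in $Z_\omega^+$ whose rescaling is $R_{r_\omega}(r_\omega^2F^\omega|_Z)$. Let $\mathcal R_0F$ be the sum of these pairs. Only neighboring tiles interact. Hence Proposition \ref{prop:runge}, \eqref{ansatz} and \eqref{scaledL} give
\[
\|\mathcal R_0\|\le C_0C_\kappa,\qquad\|\mathcal L\mathcal R_0-\mathrm{Id}\|\le C_0(\kappa+C_\kappa\lambda^2),
\]
with $C_0$ independent of $\kappa$ and $\lambda$. Fix $\kappa=1/(4C_0)$. For small $\lambda$, the operator $\mathcal R=\mathcal R_0(\mathcal L\mathcal R_0)^{-1}$ is a right inverse of $\mathcal L$, bounded independently of $\lambda$.

\textbf{\textit{The nonlinear equation.}} Let $w\in\mathcal X$ be the pair whose rescaling on $Z$ is $r_\omega^k(v_*,\sB_*)$ if $r_\omega\le\lambda$, and zero otherwise. Then $\|w\|_{\mathcal X}\le C$. Proposition \ref{prop:ripple} gives $\mathcal L_r(v_*,\sB_*)=O(r^2)$, so $\|\mathcal Lw\|_{\mathcal Y}\le C\lambda^2$ by \eqref{scaledL}. Consider the map
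\[
F\longmapsto F-\mathcal E(\lambda w+\mathcal RF).
\]
Its value at $0$ has norm at most $C\lambda^2$, and its Lipschitz constant on $\{\|F\|_{\mathcal Y}\le\lambda\}$ is at most $C\lambda$. For small $\lambda$ it has a fixed point with $\|F\|_{\mathcal Y}\le C\lambda^2$. Put $(v,\sB)=\lambda w+\mathcal RF$, $u=\mathcal U+v$ and $A=\mathrm{Id}+\sB$. The equation holds off $\mathcal C$, and \eqref{shape} follows from \eqref{ansatz} and the embedding $W^{2,q}(Z)\subset C^1(Z)$.

\textbf{\textit{Extension across $\mathcal C$.}} On $Z_\omega$ we have $\dist(\cdot,\mathcal C)\simeq r_\omega$ and $|\nabla^i\sB|\le C\lambda r_\omega^{k-i}$ for $i\le k$. So $\sB$, extended by zero, is in $C^{k-1,1}$ and is $O(\lambda)$. In a fixed norm on $\mathcal T$, we have $|u|\le Cr_\omega$ and $|\nabla u|\le C$ on $Z_\omega$. So $u$ extends by zero to an odd Lipschitz function. The weak equation holds for even test functions by symmetry. It holds for odd ones because they are $H^1$ limits of test functions that vanish near $\{x=0\}$.
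\end{proof}

\section{Completion of the construction}\label{sec:end}

For an infinite word $\varpi$, let $t_\varpi$ be the limit of $t_\omega$ over its prefixes. Put
\[
\mu=2+\frac{k+1}m.
\]

\begin{proposition}\label{prop:points}
For small $\lambda$, the solution of Proposition \ref{prop:glue} has the following properties.
\begin{enumerate}
\item $X_\varpi\in S_{t_\varpi}$ for every infinite word $\varpi$.
\item If $r_\omega$ is sufficiently small and $|t-t_\omega|\le r_\omega^\mu$, then
\[
\cH^{n-2}\big(S_t\cap Z_\omega\cap\{x=0\}\big)\ge cr_\omega^{n-2}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\omega$ be a prefix of $\varpi$ with $r=r_\omega\le\lambda$. The ball $B_{r/2}(X_\varpi)$ is covered by $\mathcal C$ and the tiles $Z_\zeta$ of the words $\zeta$ beginning with $\omega$. On such a tile, $|J_{r,t_\zeta}u|\le|J_{r_\zeta,t_\zeta}u|\le C$ by \eqref{shape}. Since $|t_\varpi-t_\zeta|\le r^2$, \eqref{jets} gives $|u(\cdot,t_\varpi)|\le Cr^{2m+1}$ there. So $u(\cdot,t_\varpi)$ vanishes to order at least $2m+1$ at $X_\varpi$.

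(2) Write $r=r_\omega$ and $t=t_\omega+r^2s$, so that $|s|^m\le r^{k+1}$. For $X=(0,y)$ near $Y_*$, apply $e^{s\sT_r}$ to $\partial_xu^\omega(X)$ and take the zeroth component. By \eqref{shape} and Proposition \ref{prop:ripple},
\begin{align*}
r^{-2m}\partial_xu(X_\omega+rX,t)&=r^{-2m}\partial_xU(0,r^2s)+\lambda r^k\big(y_1-\tfrac12+O(|s|+\lambda)\big)\\
&=\lambda r^k\big(y_1-\tfrac12+O(|s|+\lambda+r/\lambda)\big).
\end{align*}
Fix a small cube in $\{x=0\}$ centered at $Y_*$. If $\lambda$ is small, and then $r$ is small, this function has opposite signs on the two faces orthogonal to the $y_1$-axis. Its zero set in the cube therefore projects onto an $(n-2)$-dimensional face. All these zeros correspond to singular points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
\textbf{\textit{The set of times.}} For (1), choose $m$ so large that $\mu<3$ and $\mu\gamma<1$. For small $\theta$ put
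\[
G=\lceil\theta^{-(k+2)\gamma}\rceil,\qquad N'=\lfloor c_n\theta^{1-n}/G\rfloor,\qquad N=GN'.
\]
Since $(k+2)\gamma<n-1$, we have $N\simeq\theta^{1-n}$ as $\theta\to0$. Fix $\theta$ so small that
\begin{equation}\label{theta}
G\theta^{k+2}<1,\qquad N'\ge\theta^{-s},\qquad NG^{-\mu/(k+2)}\theta^{n-2}>1.
\end{equation}
The last condition can be met because its left side is comparable to $\theta^{\mu\gamma-1}$. Give each letter a label $\ell\in\{0,\dots,G-1\}$, using each label $N'$ times, and set
\[
t_\omega=1+\lambda^2\sum_{i=1}^{|\omega|}\theta^{(k+2)i}\,\frac{\ell(\omega_i)}G.
\]
These times satisfy \eqref{times}. Take $\lambda$ as in Proposition \ref{prop:points}. The set $E$ of all $t_\varpi$ is self-similar, with $G$ disjoint pieces of ratio $\theta^{k+2}$. Hence $\dim_HE=\log G/\log\theta^{-(k+2)}\ge\gamma$.

\textbf{\textit{Dimension and measure of the slices.}} A time $t\in E$ determines a sequence of labels. By Proposition \ref{prop:points}(1), $S_t$ contains $X_\varpi$ for every $\varpi$ with these labels. These points form a Cantor set with $N'$ well-separated branches of ratio $\theta$ at each step. By the mass distribution principle, $\dim_HS_t\ge\log N'/\log(1/\theta)\ge s$.

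For large $j$ let $i=\lceil j\mu/(k+2)\rceil\le j$. There are $N^jG^{-i}$ words $\omega$ of length $j$ whose first $i$ labels are those of $t$. They satisfy $|t-t_\omega|\le\theta^{(k+2)i}\le r_\omega^\mu$, and their tiles are disjoint. By Proposition \ref{prop:points}(2) and \eqref{theta},
\[
\cH^{n-2}(S_t\cap\{x=0\})\ge cG^{-1}\big(NG^{-\mu/(k+2)}\theta^{n-2}\big)^j\longrightarrow\infty.
\]

\textbf{\textit{Failure of integrability.}} For (2), choose $m$ with $\mu<p$. Take $N=\lfloor c_n\theta^{1-n}\rfloor$ and $t_\omega=1$ for all $\omega$. For large $j$, Proposition \ref{prop:points}(2) gives
\[
\int_{|t-1|\le\theta^{\mu j}}\cH^{n-2}(S_t\cap\{x=0\})^p\,dt\ge c\big(N^p\theta^{(n-2)p+\mu}\big)^j.
\]
The quantity in parentheses is comparable to $\theta^{\mu-p}$. For small $\theta$ the right side therefore tends to infinity.

\textbf{\textit{Passing to a domain.}} Being odd and periodic, $u$ vanishes at $x=\pm\pi$. Choose a smooth embedding $\Gamma:\T^{n-1}\to\R^n$, with unit normal $\mathbf n$. Let $\mathcal J(\sigma,y)>0$ be the Jacobian of $(\sigma,y)\mapsto\Gamma(y)+\sigma\mathbf n(y)$ for small $\sigma$. For small $\eps>0$ define $\sigma(x,y)$ by $\int_0^{\sigma(x,y)}\mathcal J(\sigma',y)\,d\sigma'=\eps x$. Then
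\[
\Xi(x,y)=\Gamma(y)+\sigma(x,y)\mathbf n(y)
\]
is a diffeomorphism, with constant Jacobian $\eps$, from $[-\pi,\pi]\times\T^{n-1}$ onto the closure of a bounded smooth domain $\Omega$. Consequently $u\circ\Xi^{-1}$ solves \eqref{dirichlet} with the matrix
\[
(D\Xi\,A\,D\Xi^T)\circ\Xi^{-1}\in C^{k-1,1}(\overline\Omega).
\]
It is nonzero by \eqref{shape}. It takes values in $\mathcal T$, so it has at most $m+1$ eigenmodes. The singular points found above are mapped into the compact set $K=\Xi(\{x=0\})\subset\Omega$, and $\Xi$ is bi-Lipschitz. This proves Theorem \ref{thm:sharp}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} S. Angenent, \emph{The zero set of a solution of a parabolic equation}, J. Reine Angew. Math. 390 (1988), 79--96.

\bibitem{CNV} J. Cheeger, A. Naber and D. Valtorta, \emph{Critical sets of elliptic equations}, Comm. Pure Appl. Math. 68 (2015), 173--209.

\bibitem{CW} X. Chen and J. Wang, \emph{Singular sets of homogeneous Dirichlet heat flows at large time}, arXiv:2611.05053.

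\bibitem{Ch} X.-Y. Chen, \emph{A strong unique continuation theorem for parabolic equations}, Math. Ann. 311 (1998), 603--630.

\bibitem{vdD} L. van den Dries, \emph{Tame Topology and O-minimal Structures}, Cambridge University Press, 1998.

\bibitem{EFV} L. Escauriaza, F. J. Fern\'andez and S. Vessella, \emph{Doubling properties of caloric functions}, Appl. Anal. 85 (2006), 205--223; arXiv:math/0611462.

\bibitem{FKR} A. Ferone, M. V. Korobkov and A. Roviello, \emph{On some universal Morse--Sard type theorems}, J. Math. Pures Appl. 139 (2020), 1--34.

\bibitem{FRS} A. Figalli, X. Ros-Oton and J. Serra, \emph{The singular set in the Stefan problem}, J. Amer. Math. Soc. 37 (2024), 305--389.

\bibitem{HKM} M. Hallgren, R. Koirala and Z. Ma, \emph{Structure theory of parabolic nodal and singular sets}, arXiv:2511.11570.

\bibitem{H94} Q. Han, \emph{Singular sets of solutions to elliptic equations}, Indiana Univ. Math. J. 43 (1994), 983--1002.

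\bibitem{H98} Q. Han, \emph{On the Schauder estimates of solutions to parabolic equations}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 27 (1998), 1--26.

\bibitem{HHL} Q. Han, R. Hardt and F.-H. Lin, \emph{Geometric measure of singular sets of elliptic equations}, Comm. Pure Appl. Math. 51 (1998), 1425--1443.

\bibitem{HL} Q. Han and F.-H. Lin, \emph{Nodal sets of solutions of parabolic equations II}, Comm. Pure Appl. Math. 47 (1994), 1219--1238.

\bibitem{HHHN} R. Hardt, M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof and N. Nadirashvili, \emph{Critical sets of solutions to elliptic equations}, J. Differential Geom. 51 (1999), 359--373.

\bibitem{HJ} Y. Huang and W. Jiang, \emph{The nodal sets of solutions to parabolic equations}, arXiv:2406.05877.

\bibitem{Lin} F.-H. Lin, \emph{Nodal sets of solutions of elliptic and parabolic equations}, Comm. Pure Appl. Math. 44 (1991), 287--308.

\bibitem{NV} A. Naber and D. Valtorta, \emph{Volume estimates on the critical sets of solutions to elliptic PDEs}, Comm. Pure Appl. Math. 70 (2017), 1835--1897.

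\bibitem{Wh} H. Whitney, \emph{A function not constant on a connected set of critical points}, Duke Math. J. 1 (1935), 514--517.

\bibitem{Yo} Y. Yomdin, \emph{The geometry of critical and near-critical values of differentiable mappings}, Math. Ann. 264 (1983), 495--515.

\end{thebibliography}

\end{document}
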